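\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[body={16cm,24cm}]{geometry}
\usepackage{amssymb,mathrsfs,mathtools,dsfont,longtable,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathscr P}
\newcommand{\KK}{\mathscr K}
\newcommand{\UU}{\mathscr U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfd}{\mathsf d}
\newcommand{\one}{\mathds 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ubar}{\underline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\mathrm d}
\newcommand{\pL}{\mathbf L}
\newcommand{\E}{\mathbf E}

\newtheorem{theorem}{\textbf{Theorem}}[section]
\newtheorem*{theorem*}{\textbf{Theorem}}
\newtheorem{proposition}[theorem]{\textbf{Proposition}}
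\newtheorem{lemma}[theorem]{\textbf{Lemma}}
\newtheorem{corollary}[theorem]{\textbf{Corollary}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\textbf{Definition}}
\newtheorem{assumption}[theorem]{\textbf{Assumption}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Multi-agent systems with singular repulsion]{Multi-agent systems with singular repulsion and arbitrary initial configurations: Mean-field limit and Gamma-convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Newtonian multi-agent systems in which the agents repel each other with a force of size $|x|^{-\alpha}$, $0<\alpha<1$, without cutoff or noise. In dimension $d\ge3$ we prove the mean-field limit for \emph{every} sequence of initial configurations converging in the quadratic Wasserstein distance to a bounded, compactly supported density. No randomness, separation or rate of convergence is required, and the statement is false for $\alpha\ge1$. In dimension $d\ge2$ we show that all limits of controlled trajectories with bounded cost solve a weak form of the controlled Vlasov equation. In particular, this equation has global weak solutions for measure data. As an application we obtain Gamma-convergence results for the associated optimal control problems. The proofs combine compensated integrability with a normal form in which potential energy is treated as a variance of the velocity.
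\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The control of a large population of interacting agents is usually studied through its mean-field approximation, in which the agents are replaced by their distribution. For regular interactions this replacement is well justified. The uncontrolled case goes back to \cite{BH,Dob}. Optimal control problems were treated in \cite{FS} for Lipschitz feedbacks, in \cite{FLOS} for measurable controls, and by Cavagnari, Lisini, Orrieri and Savar\'e \cite{CLOS} for general Lipschitz dynamics. In \cite{CLOS} the initial configurations are only required to converge in a Wasserstein space, and the planner may act on each agent separately.

Repulsion at short distance, however, is commonly modelled by an unbounded force. In this paper we ask whether a limit theory of the same generality exists for the system
\begin{equation}\label{eq:intro}
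\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j=1}^N K(x_i-x_j)+u_i,\qquad K(x)=\frac{x}{|x|^{1+\alpha}},
\end{equation}
where $x_i,v_i\in\R^d$ and $u_i$ is a control. Its formal limit is the Vlasov equation
\begin{equation}\label{eq:vlasov}
\partial_t\mu+v\cdot\nabla_x\mu+\operatorname{div}_v\big((K*\rho+\ubar u)\mu\big)=0,
\end{equation}
where $\rho$ is the spatial marginal of $\mu$.

\smallskip
\textbf{Singular forces without control.} In dimension $d\ge2$, the derivations of \eqref{eq:vlasov} with an unbounded force and no cutoff that we know of all restrict the initial configurations. The closest work is that of Hauray and Jabin \cite{HJ1,HJ2}. They treat $\alpha<1$, with either sign of the force, assuming a lower bound on the distance between particles in phase space and a density bound at a scale polynomially small in $N$. Bresch, Duerinckx and Jabin \cite{BDJ} prove propagation of chaos for $K\in L^2_{\rm loc}$, and Duerinckx and Jabin \cite{DJ} reach the two-dimensional Coulomb force; see also \cite{NN}. These results allow stronger singularities, but they concern random and nearly independent data. The theorem of Duerinckx and Serfaty \cite{Serf} is deterministic, but the limit has to be monokinetic. General configurations are covered in \cite{Hau} for the one-dimensional Coulomb force, which is bounded.

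\smallskip
\textbf{Singular forces with control.} A control problem for a first order diffusive model with Coulomb interaction is studied in \cite{CWW}. For \eqref{eq:intro} there is a specific obstacle. The kinetic results above rely on the fact that dangerous configurations are either never reached or unlikely. A planner can steer the agents into exactly those configurations. A lower bound for the optimal cost therefore needs estimates that hold along \emph{all} trajectories.

\smallskip
\textbf{Mean-field limit.} Our first result removes the restrictions on the initial configurations (see Theorem \ref{thm:MF}, which also allows controls).

\begin{theorem*}[mean-field limit]
Let $d\ge3$ and $0<\alpha<1$, and let $f_0$ be a bounded, compactly supported probability density. Let $\mu^N_t$ be the empirical measures of any solutions of \eqref{eq:intro} with $u_i=0$, and let $f$ solve \eqref{eq:vlasov} with $\ubar u=0$. Then, for every $T>0$,
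\[
W_2(\mu^N_0,f_0)\to0\quad\Longrightarrow\quad\sup_{t\le T}W_2(\mu^N_t,f_t)\to0.
\]
\end{theorem*}

The particles may start arbitrarily close to each other, form clusters or collide. The implication fails for every $\alpha\ge1$ (Section \ref{sec:counter}), so its range of validity is exactly the one in which the potential is locally bounded.

\smallskip
\textbf{Consistency for arbitrary controls.} The second result makes no assumption on the limit (see Theorem \ref{thm:cons} and Corollary \ref{cor:closure}).

\begin{theorem*}[consistency]
Let $d\ge2$ and $0<\alpha<1$. The empirical measure of every solution of \eqref{eq:intro} satisfies the weak form of \eqref{eq:vlasov}, with $K$ suitably regularized at scale $\lambda$, up to an error $C\lambda^{(1-\alpha)/2}$. The constant depends on the solution only through its initial kinetic energy and its control cost.
\end{theorem*}

It follows that \eqref{eq:vlasov} has a global weak solution, in the principal value sense of Definition \ref{def:E}, for every initial probability measure with finite second moment. This is a kinetic counterpart of Delort's theorem \cite{Del}.

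\smallskip
\textbf{Approximation by finite particle systems.} For a quadratic control cost we deduce the following statement (see Theorem \ref{thm:gamma}). A trajectory is called \emph{regular} if $|K|*\rho$ is square integrable with respect to $\rho_t\,\d t$.

\begin{theorem*}[Gamma-convergence]
Let $d,\alpha,f_0$ be as in the first theorem and let $W_2(\mu_0^N,f_0)\to0$. The $\Gamma$-$\liminf$ inequality for the $N$-agent costs holds at every trajectory, and the $\Gamma$-$\limsup$ inequality holds at every regular one. The optimal values converge if the limit problem has a minimizing sequence of regular trajectories. They always converge if the controls are restricted to feedbacks with a fixed Lipschitz bound.
\end{theorem*}

We do not know whether regular minimizing sequences always exist. A congestion penalty of any positive weight removes this issue (Corollary \ref{cor:cong}). We also leave open the first theorem for $d=2$ and the case of attractive forces.

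\smallskip
\textbf{Method.} After the usual symmetrization \cite{Del}, a pair of nearby particles contributes to the evolution of $\int\varphi\,\d\mu^N$ essentially the term $K(x_{ij})\cdot D_v^2\varphi\,v_{ij}$, where $x_{ij},v_{ij}$ are the relative position and velocity. We split $v_{ij}$ into two components.

The component orthogonal to $x_{ij}$ is estimated by Serre's compensated integrability \cite{Ser1}, applied to planar projections of the mass-momentum tensor. As in \cite{IK}, the stress is carried by the segments joining the particles. Serre applied his theory to Vlasov equations and to hard spheres in \cite{Ser2,Ser3}, and its one-dimensional case is an interaction estimate of the type introduced by Glimm \cite{Gli}. What we add is the observation that the determinant of this tensor controls the angular momentum of close pairs, with a power of their distance that is sufficient exactly when $\alpha<1$.

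The component parallel to $x_{ij}$ gives a time derivative, which we remove by a normal form in the spirit of \cite{Sha}. Each particle is given a Gaussian velocity distribution whose covariance records its short-range potential energy.

For the mean-field limit we propagate a mesoscopic density bound, as in \cite{HJ1,HJ2}. This requires the previous estimates in a single cell of phase space, with errors proportional to the mass of that cell. A cutoff in velocity destroys the conservation laws behind compensated integrability, and recovering the estimates is the main technical step.

\smallskip
\textbf{Structure of the paper.} Sections \ref{sec:prel} and \ref{sec:problems} contain the notation and the control problems. Section \ref{sec:CI} is devoted to compensated integrability, and Section \ref{sec:cons} to the normal form and the consistency theorem. The localization is carried out in Section \ref{sec:local}. We prove the mean-field limit in Section \ref{sec:MF} and the Gamma-convergence results in Section \ref{sec:gamma}. The appendix shows that particle trajectories exist for all initial data.

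\section{Preliminaries and notations}\label{sec:prel}

We fix $d\ge2$, $\alpha\in(0,1)$ and $T>0$, and we use the following symbols.

{\small\begin{longtable}{ll}
$z=(x,v)$&a point of the phase space $\R^{2d}$;\\
$\la z\ra$&$(1+|z|^2)^{1/2}$;\\
$a\odot b$&$\frac12(a\otimes b+b\otimes a)$;\\
$\PP_q$, $W_q$&the Wasserstein space of order $q$ over $\R^{2d}$ and its distance;\\
$\rho[\mu]$&the spatial marginal of $\mu$, also denoted by $\rho$;\\
$x_{ij}$, $v_{ij}$, $r_{ij}$&$x_i-x_j$, $v_i-v_j$, $|x_i-x_j|$;\\
$v_{ij}^\perp$&the component of $v_{ij}$ orthogonal to $x_{ij}$;\\
$\xi_i$&the space-time velocity $(1,v_i)\in\R^{1+d}$;\\
$\varphi_i$&the value of a function $\varphi$ at $(t,z_i(t))$;\\
$\Gamma(v)$&$\min\{|v|,|v|^2\}$;\\
$G_\ell(x)$&$(1+|x|/\ell)^{-d-2}$.
\end{longtable}}

The letter $C$ denotes constants that never depend on the number of particles.

\subsection{Splitting of the force}
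Let $K$ be as in \eqref{eq:intro}, with $K(0)=0$. Fix a smooth function $\zeta$ on $[0,\infty)$ with $\one_{[0,1/2]}\le\zeta\le\one_{[0,1]}$. For $0<\lambda\le1/4$ we set
\[
g_\lambda(r):=\zeta(r/\lambda)\frac{r^{1-\alpha}}{1-\alpha},\qquad K^<_\lambda(x):=g_\lambda'(|x|)\frac x{|x|},\qquad K^>_\lambda:=K-K^<_\lambda,
\]
with $K^<_\lambda(0)=0$. The kernel $K^>_\lambda$ is smooth, and
\begin{equation}\label{eq:split}
|K^<_\lambda(x)|\le C|x|^{-\alpha}\one_{|x|\le\lambda},\qquad |K^>_\lambda(x)|+|x||\nabla K^>_\lambda(x)|\le C|x|^{-\alpha}\one_{|x|\ge\lambda/2}.
\end{equation}

\subsection{Particle systems}
We consider $N$ particles of mass $\mm>0$. \emph{From now on every sum over a particle index carries a factor $\mm$.} For instance, $\sum_{ij}$ stands for $\mm^2\sum_{i,j=1}^N$. We take $\mm=1/N$ except after the rescaling used in Section \ref{sec:local}, and we write $\mu^N_t=\sum_i\delta_{z_i(t)}$. Negative powers of $r_{ij}$ are set equal to zero when $r_{ij}=0$.

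A \emph{solution} with controls $u_i\in L^2(0,T;\R^d)$ is a family of absolutely continuous curves $z_i=(x_i,v_i)$ such that $r_{ij}^{-\alpha}\in L^1(0,T)$ for all $i,j$ and
\begin{equation}\label{eq:P}
\dot x_i=v_i,\qquad\dot v_i=\sum_jK(x_{ij})+u_i\qquad\text{a.e. in }(0,T).
\end{equation}
For a.e. $t$, $r_{ij}=0$ implies $v_{ij}=0$. If $\Phi$ is continuous, smooth away from the origin, and $|\nabla\Phi(x)|\le C|x|^{-\alpha}$, then $\Phi(x_{ij})$ is absolutely continuous and obeys the chain rule. This follows by cutting off $\Phi-\Phi(0)$ near the origin and using dominated convergence. In particular,
\[
\frac{\d}{\d t}\Big(\frac12\sum_i|v_i|^2-\frac12\sum_{ij}g_{1/4}(r_{ij})\Big)=\sum_iv_i\cdot\Big(\sum_jK^>_{1/4}(x_{ij})+u_i\Big).
\]
Since $g_{1/4}$ and $K^>_{1/4}$ are bounded, for $\mm=1/N$ we obtain
\begin{equation}\label{eq:energy}
\sup_{t\le T}\sum_i|v_i(t)|^2\le C(1+E),\qquad E:=\sum_i|v_i(0)|^2+\int_0^T\sum_i|u_i|^2\,\d t.
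\end{equation}

\section{The optimal control problems}\label{sec:problems}

\begin{assumption}[State cost]
The functional $\cS:C([0,T];\PP_1)\to[0,+\infty)$ is continuous.
\end{assumption}

\begin{definition}[Finite particle problem $(\pL^N)$]
The cost of a solution of \eqref{eq:P} is
\[
J_{\pL^N}(z,u):=\frac12\int_0^T\sum_i|u_i|^2\,\d t+\cS(\mu^N).
\]
The \emph{value function} $V_{\pL^N}(\mu_0^N)$ is its infimum over the solutions with initial empirical measure $\mu^N_0$.
\end{definition}

\begin{definition}[Eulerian problem $(\E)$]\label{def:E}
Given $\mu_0\in\PP_2$, we write $(\mu,\ubar u)\in\cA_\E(\mu_0)$ if
\begin{itemize}
\item[(i)] $\mu\in C([0,T];\PP_1)$ starts from $\mu_0$ and has bounded second moments, and $\ubar u\in L^2(\mu_t\,\d t;\R^d)$;
\item[(ii)] for every $\varphi\in C_c^\infty(\R^{1+2d})$,
\[
\int\varphi\,\d\mu_T-\int\varphi\,\d\mu_0=\lim_{\lambda\to0}\int_0^T\!\!\int\Big(\partial_t\varphi+v\cdot\nabla_x\varphi+(K^>_\lambda*\rho_t+\ubar u)\cdot\nabla_v\varphi\Big)\d\mu_t\,\d t.
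\]
\end{itemize}
The pair is \emph{regular} if, with $k(x):=|x|^{-\alpha}$ and $k(0):=+\infty$,
\begin{equation}\label{eq:reg}
\int_0^T\!\!\int(k*\rho_t)^2\,\d\rho_t\,\d t<+\infty.
\end{equation}
We set $J_\E(\mu,\ubar u):=\frac12\int_0^T\!\int|\ubar u|^2\,\d\mu_t\,\d t+\cS(\mu)$. Its infimum over $\cA_\E(\mu_0)$ is denoted by $V_\E(\mu_0)$, and its infimum over the regular pairs by $V^{\rm reg}_\E(\mu_0)$.
\end{definition}

If $k*\rho_t\in L^1(\rho_t\,\d t)$, then (ii) is the usual distributional form of \eqref{eq:vlasov}, by \eqref{eq:split} and dominated convergence. Since $2\alpha<d$, condition \eqref{eq:reg} holds whenever $\rho\in L^2((0,T)\times\R^d)$.

For $L>0$ let $\UU_L$ be the set of Borel \emph{feedbacks} $\ubar u:[0,T]\times\R^{2d}\to\R^d$ which are bounded by $L$ and $L$-Lipschitz in $z$. It is weakly$^*$ sequentially compact in $L^\infty$. For $\ubar u\in\UU_L$, the system \eqref{eq:P} with $u_i=\ubar u(t,z_i)$ has a solution from every initial configuration (Appendix \ref{app}).

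\begin{remark}[Bounded solutions]\label{rem:bounded}
Let $\ubar u\in\UU_L$ and let $f_0$ be a bounded, compactly supported probability density. Then \eqref{eq:vlasov} has exactly one bounded, compactly supported solution $f$ on $[0,T]$. This is classical (see \cite{HJ2} for $\ubar u=0$), and we recall why. Since $\alpha+1<d$, a bounded $\rho$ generates a Lipschitz field. The inequality
\[
|K(x)-K(y)|\le C|x-y|\big(|x|^{-1-\alpha}+|y|^{-1-\alpha}\big)
\]
and Gronwall's lemma along characteristics give local existence and uniqueness. Moreover $\|f_t\|_\infty\le e^{dLt}\|f_0\|_\infty$ and $\|K*\rho\|_\infty\le C\|\rho\|_\infty^{\alpha/d}$. Hence the maximal speed $P$ satisfies $\dot P\le C(1+P^\alpha)$, and the solution is global.
\end{remark}

\section{Estimates by compensated integrability}\label{sec:CI}

In this section $\mm$ is arbitrary and $I$ is a compact time interval. For $V\in\R^d$, let $\KK_V$ be the set of smooth convex functions $\psi(t,x)$ on $\R^{1+d}$ such that $|\nabla_x\psi|\le1$ and $|\partial_t\psi+V\cdot\nabla_x\psi|\le1$. The symbols $\nabla\psi$ and $D^2\psi$ refer to all the variables $(t,x)$. Given $\psi\in\KK_V$, we put
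\[
q_i:=D^2\psi_i[\xi_i,\xi_i],\qquad s_{ij}:=\one_{r_{ij}\le1}\,K(x_{ij})\cdot(\nabla_x\psi_i-\nabla_x\psi_j).
\]
Both quantities are nonnegative. For $s_{ij}$ this is due to the repulsive sign of $K$.

\begin{definition}
For a Borel weight $w:\R^{2d}\to[0,\infty)$ we set
\[
\cQ_V[w]:=\sup_{\psi\in\KK_V}\int_I\sum_iw_i\Big(q_i+\sum_js_{ij}\Big)\d t.
\]
Here and below, sets are identified with their characteristic functions.
\end{definition}

The functional $\cQ_V$ is monotone and subadditive, and
\begin{equation}\label{eq:frame}
\cQ_V[w]\le(1+|V-V'|)\,\cQ_{V'}[w].
\end{equation}

\begin{proposition}\label{prop:CI}
Let $S,S'\subset\R^{2d}$ be Borel sets with $\cQ_V[S]\le Q$ and $\cQ_V[S']\le Q'$. For $0<\delta\le1/2$,
\begin{align}
\int_I\sum_{\substack{z_i\in S,\ z_j\in S'\\ r_{ij}\le\delta}}|v_{ij}|^2\,\d t+\int_I\sum_{\substack{z_i\in S,\ z_k\in S',\ j\\ r_{ij},r_{ik}\le\delta}}r_{ij}^{1-\alpha}\,\d t&\le C\delta\,QQ',\label{eq:CI1}\\
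\int_I\sum_{\substack{z_i,z_j\in S\\ r_{ij}\le\delta}}r_{ij}|v_{ij}^\perp|\,\d t&\le C\delta^{(3+\alpha)/2}Q^{3/2}.\label{eq:CI2}
\end{align}
\end{proposition}

\begin{proof}
We may assume $Q,Q'>0$. After recording which indices belong to $S$ and $S'$ at each time, a Galilean change of frame reduces the proof to $V=0$.

\textbf{Step 1.} Identify $x_{ij}$ with $(0,x_{ij})$ and consider the positive semidefinite matrix measure
\[
\sum_{z_i\in S}\Big(\xi_i\otimes\xi_i\,\delta_{x_i}+\sum_{j:\,r_{ij}\le1}r_{ij}^{-1-\alpha}\,x_{ij}\otimes x_{ij}\int_0^1\delta_{x_j+\theta x_{ij}}\,\d\theta\Big).
\]
Let $n\in\{1,2\}$. Project positions and spatial components on $n$ coordinate axes, and let $A(t,y)$, $y\in\R^n$, be the average of the resulting measure over the ball $B_{3\delta}(y)$. This is a bounded, compactly supported field of matrices of size $1+n$ on $I\times\R^n$. By the definition of $\cQ_0$, we have $\int A:D^2\psi\le Q$ for every smooth convex $1$-Lipschitz function $\psi$ on $\R^{1+n}$. We claim that
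\begin{equation}\label{eq:serre}
\int(\det A)^{1/n}\,\d t\,\d y\le CQ^{1+1/n}.
\end{equation}
We repeat the argument of \cite{Ser1}. Let $h=(\det A)^{1/n}$ and suppose $H=\int h>0$. By Brenier's theorem \cite{Bre} there is a convex $1$-Lipschitz function $\psi$ whose gradient pushes $h/H$ to the uniform distribution on the unit ball $B\subset\R^{1+n}$. By \cite[Theorem 4.4]{McC}, its pointwise Hessian satisfies $\det D^2\psi=|B|h/H$ a.e. on $\{h>0\}$. The arithmetic-geometric mean inequality gives $A:D^2\psi\ge C^{-1}hH^{-1/(n+1)}$. Mollifying $\psi$ and using Fatou's lemma, we get $H^{n/(n+1)}\le CQ$, which is \eqref{eq:serre}.

\textbf{Step 2.} Take $n=1$ and let $A'$ be the field associated with $S'$. Step 1 applies to $A/Q+A'/Q'$, with $2$ in place of $Q$. Keeping only the mixed term of the determinant, we find
\[
\int\big(A_{00}A'_{11}+A_{11}A'_{00}-2A_{01}A'_{01}\big)\,\d t\,\d y\le CQQ'.
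\]
Let the superscript $1$ denote the chosen coordinate. Each pair in \eqref{eq:CI1} contributes $(6\delta)^{-2}(v^1_{ij})^2$ to the integrand, and each triple contributes $(6\delta)^{-2}r_{ij}^{-1-\alpha}(x^1_{ij})^2$, for all $y$ with $|y-x_i^1|<2\delta$. All other contributions are nonnegative. Summing over the coordinate axes gives \eqref{eq:CI1}.

\textbf{Step 3.} Take $n=2$. In this step vectors are projected on the chosen coordinate plane. For $a\in\R^d$, consider the group of particles of $S$ whose position in $\R^d$ lies in $B_\delta(a)$. Let $m$ be its mass, and put $\mathcal X=\sum x_{ij}\otimes x_{ij}$ and $\mathcal V=\sum v_{ij}\otimes v_{ij}$, with sums over the group. The $3\times3$ matrix $A_a:=\sum\xi_i\otimes\xi_i+\delta^{-1-\alpha}\mathcal X$ satisfies
\[
\det A_a=m\det\Big(\frac{\mathcal V}{2m}+\delta^{-1-\alpha}\mathcal X\Big)\ge\frac{\mathcal V_{11}\mathcal X_{22}+\mathcal V_{22}\mathcal X_{11}}{2\delta^{1+\alpha}}\ge\frac1{4\delta^{1+\alpha}}\Big(\sum|x_{ij}\wedge v_{ij}|\Big)^2.
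\]
Here we used an orthonormal basis of the plane that diagonalizes $\mathcal X$, and then the Cauchy--Schwarz inequality.

Let $a$ range over $\{y\}\times\frac{\delta}{2\sqrt d}\Z^{d-2}$. The balls $B_\delta(a)$ have bounded overlap, so $A(t,y)\ge C^{-1}\delta^{-2}\sum_aA_a$. By Minkowski's determinant inequality, $\det^{1/2}$ is superadditive on positive semidefinite $3\times3$ matrices. Hence
\[
(\det A(t,y))^{1/2}\ge C^{-1}\delta^{-3-(1+\alpha)/2}\sum_a\ \sum_{i,j\text{ in the group of }a}|x_{ij}\wedge v_{ij}|.
\]
Every pair in \eqref{eq:CI2} appears on the right for all $y$ in a disc of radius $\delta/4$. We integrate, use \eqref{eq:serre}, and sum over the coordinate planes.
\end{proof}

We introduce the three-particle quantity
\[
\tau_{ijk}:=\one_{0<r_{ij}\le1}\,r_{ij}^{1-\alpha}(r_{ij}+r_{ik})^{-\alpha}\,G_1(x_{ik}),
\]
which satisfies $\tau_{ijk}\le C\tau_{jik}$. Since $\alpha<1$, Proposition \ref{prop:CI} can be summed over the scales $2^{-n}\delta$. This gives, for $\delta\le1/2$,
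\begin{align}
\int_I\sum_{\substack{z_i\in S,\ z_j\in S'\\ r_{ij}\le\delta}}r_{ij}^{-\alpha}|v_{ij}|^2\,\d t+\int_I\sum_{\substack{z_i\in S,\ z_k\in S',\ j\\ r_{ij},r_{ik}\le\delta}}\tau_{ijk}\,\d t&\le C\delta^{1-\alpha}QQ',\label{eq:D1}\\
\int_I\sum_{\substack{z_i,z_j\in S\\ r_{ij}\le\delta}}r_{ij}^{-\alpha}|v_{ij}^\perp|\,\d t&\le C\delta^{(1-\alpha)/2}Q^{3/2}.\label{eq:D2}
\end{align}

\section{Consistency with the Eulerian formulation}\label{sec:cons}

The goal of this section is the following estimate, which we prove after introducing the normal form.

\begin{theorem}[Consistency]\label{thm:cons}
Let $\varphi\in C^\infty(\R^{1+2d})$ have bounded derivatives of every order $n\ge2$. For every solution of \eqref{eq:P} with $\mm=1/N$, all $0\le t_0\le t_1\le T$ and all $0<\lambda\le1/4$,
\[
\bigg|\Big[\sum_i\varphi_i\Big]_{t_0}^{t_1}-\int_{t_0}^{t_1}\sum_i\Big(\partial_t\varphi_i+v_i\cdot\nabla_x\varphi_i+\big(K^>_\lambda*\rho^N_t(x_i)+u_i\big)\cdot\nabla_v\varphi_i\Big)\d t\bigg|\le C\lambda^{(1-\alpha)/2}.
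\]
The constant depends only on $d,\alpha,T,\zeta,\varphi$ and on an upper bound for the quantity $E$ in \eqref{eq:energy}.
\end{theorem}

\subsection{A Gaussian normal form}\label{sec:NF}
Let $\mm$ be arbitrary, fix $\lambda$, and write \eqref{eq:P} as
\begin{equation}\label{eq:F}
\dot v_i=\sum_jK^<_{ij}+F_i,\qquad K^<_{ij}:=K^<_\lambda(x_{ij}).
\end{equation}
Let $\sigma$ be a constant with $\sum_jg_\lambda(r_{ij})\le\sigma$ for all $i$ and $t$. We define
\[
\Sigma(x):=g_\lambda(|x|)\frac{x\otimes x}{|x|^2},\qquad\Theta_i:=\sigma\,\mathrm{Id}-\sum_j\Sigma(x_{ij}),
\]
so that $0\le\Theta_i\le\sigma\,\mathrm{Id}$. Differentiating separately the length and the direction of $x_{ij}$, we get
\begin{equation}\label{eq:Sigmadot}
\frac{\d}{\d t}\Sigma(x_{ij})=K^<_{ij}\odot v_{ij}+O\big(\one_{r_{ij}\le\lambda}\,r_{ij}^{-\alpha}|v_{ij}^\perp|\big).
\end{equation}
Moreover $|\Sigma(x)-\Sigma(y)|\le C|x-y|(|x|+|y|)^{-\alpha}$, whence
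\begin{equation}\label{eq:Theta}
r_{ij}^{-\alpha}|\Theta_i-\Theta_j|\le C\sum_{k:\,r_{ik}\le r_{ij}+\lambda}\tau_{ijk}\qquad\text{if }r_{ij}\le1.
\end{equation}
Given a function $\varphi(t,x,v)$ and a standard Gaussian vector $\mathcal N$ in $\R^d$, we set
\[
\widetilde\varphi_i:=\mathbb E\,\varphi\big(t,x_i,v_i+\Theta_i^{1/2}\mathcal N\big).
\]
Errors will be measured by the symmetric quantity
\[
e_{ij}:=\one_{r_{ij}\le\lambda}\,r_{ij}^{-\alpha}\Big(|v_{ij}^\perp|+\Gamma(v_{ij})+r_{ij}+|\Theta_i-\Theta_j|\Big).
\]

\begin{lemma}[Normal form]\label{lem:NF}
Let $\varphi$ be smooth, with derivatives of polynomial growth. Assume one of the following:
\begin{itemize}
\item[(a)] $D_z^2\varphi$ and $D_z^3\varphi$ are bounded, and $\Omega\equiv1$;
\item[(b)] $\sigma=1$ and $|D_z^n\varphi|\le C\Omega$ for $n=1,2,3$, where $\Omega=\la z-Z(t)\ra^{-p}$ for some curve $Z$ and some $p>0$.
\end{itemize}
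Put $b_i:=\widetilde{(\nabla_v\varphi)}_i$ and $J_{ij}:=\frac12K^<_{ij}\cdot(b_i+b_j)=-J_{ji}$. Then
\begin{equation}\label{eq:NF}
\frac{\d}{\d t}\widetilde\varphi_i=\sum_jJ_{ij}+\widetilde{(\partial_t\varphi)}_i+v_i\cdot\widetilde{(\nabla_x\varphi)}_i+F_i\cdot b_i+O\Big(\sum_j(\Omega_i+\Omega_j)e_{ij}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The derivative of a Gaussian average with respect to the covariance is one half of the average of the Hessian. With $H_i:=\widetilde{(D_v^2\varphi)}_i$, the remainder in \eqref{eq:NF} is therefore
\[
\frac12\sum_j\Big(K^<_{ij}\cdot(b_i-b_j)-H_i:\frac{\d}{\d t}\Sigma(x_{ij})\Big).
\]
For $r_{ij}\le\lambda$ we have
\[
|b_i-b_j-H_iv_{ij}|\le C(\Omega_i+\Omega_j)\big(\Gamma(v_{ij})+r_{ij}+|\Theta_i-\Theta_j|\big).
\]
If $|v_{ij}|\le1$, this is Taylor's formula in $(x,v,\Theta)$. In case (b) one uses that Gaussian averages of $\Omega$ with covariance at most $\mathrm{Id}$ are comparable to $\Omega$. If $|v_{ij}|>1$, one uses $|H_i|\le C\Omega_i$, together with the Lipschitz bound on $b$ in case (a) and $|b_i|\le C\Omega_i$ in case (b). By \eqref{eq:Sigmadot}, the terms $K^<_{ij}\cdot H_iv_{ij}$ cancel.
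\end{proof}

\subsection{Proof of the consistency estimate}

\begin{proof}[Proof of Theorem \ref{thm:cons}]
\textbf{Step 1.} For $\psi\in\KK_0$, exchanging $i$ and $j$ in the force term gives
\[
\frac{\d}{\d t}\sum_i\xi_i\cdot\nabla\psi_i\ge\sum_iq_i+\frac12\sum_{ij}s_{ij}-\sum_i|u_i|.
\]
By \eqref{eq:energy}, $\cQ_0[\R^{2d}]\le C$ on $I=[0,T]$. Then \eqref{eq:D1}, \eqref{eq:D2} and \eqref{eq:Theta} yield
\begin{equation}\label{eq:eglobal}
\int_0^T\sum_{ij}e_{ij}\,\d t\le C\lambda^{(1-\alpha)/2}.
\end{equation}

\textbf{Step 2.} Take $\sigma=\lambda^{1-\alpha}/(1-\alpha)$ and an integer $n_0\ge1/(1-\alpha)$. We apply Lemma \ref{lem:NF}(a) to
\[
\phi:=\sum_{n=0}^{n_0-1}\frac1{n!}\Big(-\frac\sigma2\Delta_v\Big)^n\varphi.
\]
The function $e^{\sigma\Delta_v/2}\phi-\varphi$ and its first derivatives are $O(\sigma^{n_0})=O(\lambda)$. Consequently $\widetilde\phi_i$ differs from $\varphi_i$ by at most $C(\lambda+\Phi_i)$, where $\Phi_i:=\sum_kg_\lambda(r_{ik})\le\sigma$, and the same holds for the first derivatives.

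When we sum \eqref{eq:NF} over $i$, the terms $J_{ij}$ cancel. In view of \eqref{eq:eglobal}, it remains to bound
\[
\int_0^T\sum_i\Big(1+|v_i|+|u_i|+\sum_j|K^>_\lambda(x_{ij})|\Big)(\lambda+\Phi_i)\,\d t.
\]
All terms are $O(\lambda^{1-\alpha})$ except possibly
\[
\lambda^{1-\alpha}\int_0^T\sum_{ijk}r_{ij}^{-\alpha}\,\one_{\lambda/2\le r_{ij}\le1/2}\,\one_{r_{ik}\le\lambda}\,\d t.
\]
By \eqref{eq:CI1}, each dyadic range of $r_{ij}$ contributes at most $C\lambda^{1-\alpha}$ to this expression. The total is at most $C\lambda^{1-\alpha}|\log\lambda|\le C\lambda^{(1-\alpha)/2}$.
\end{proof}

\begin{corollary}[Compactness and closure]\label{cor:closure}
Consider solutions of \eqref{eq:P} such that $\mu_0^N\to\mu_0$ weakly, with bounded initial second moments and bounded control costs. Along a subsequence, $\mu^N\to\mu$ in $C([0,T];\PP_1)$, and there is $\ubar u$ such that $(\mu,\ubar u)\in\cA_\E(\mu_0)$ and
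\[
\int_0^T\!\!\int|\ubar u|^2\,\d\mu_t\,\d t\le\liminf_{N\to\infty}\int_0^T\sum_i|u_i|^2\,\d t.
\]
In particular, for every $\mu_0\in\PP_2$ there is $\mu$ with $(\mu,0)\in\cA_\E(\mu_0)$.
\end{corollary}

\begin{proof}
By \eqref{eq:energy}, the measures $\mu^N_t$ lie in a compact subset of $\PP_1$. For $\varphi\in C_c^\infty(\R^{2d})$ and every $\lambda$, Theorem \ref{thm:cons} gives
\[
\Big|\int\varphi\,\d(\mu^N_t-\mu^N_s)\Big|\le C\big(\lambda^{-\alpha}|t-s|+|t-s|^{1/2}+\lambda^{(1-\alpha)/2}\big).
\]
The Ascoli--Arzel\`a theorem thus applies. Along a further subsequence, the measures $\sum_iu_i\delta_{z_i}\d t$ converge to some $\ubar u\,\mu_t\,\d t$ satisfying the stated inequality \cite[Theorem 5.4.4]{AGS}. We let $N\to\infty$ and then $\lambda\to0$ in Theorem \ref{thm:cons}. For the last assertion, approximate $\mu_0$ by empirical measures and use Appendix \ref{app}.
\end{proof}

\section{Estimates localized in phase space}\label{sec:local}

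We now look for a version of \eqref{eq:eglobal} in a single cell of phase space. We work in rescaled variables: cells have size one, velocities and accelerations have size $1/\eps$, and the time interval has length at most $\eps$. Throughout the section $\lambda=1/4$, $\sigma=1$, and $\mm$ is arbitrary.

\begin{assumption}[Local bounds]\label{ass:L}
Let $d\ge3$, $p\ge3d$, $C_0\ge1$ and $\eps\in(0,1)$, and set
\[
\kappa:=\eps^{d-1-\alpha},\qquad\eta:=\kappa/\eps=\eps^{d-2-\alpha}.
\]
We are given a solution of \eqref{eq:F} on an interval $I=[t_0,t_1]$ with $|I|\le\eps$, such that
\begin{enumerate}[label=(L.\arabic*)]
\item\label{L1} $\sum_{i:\,|x_i-x|\le1}(1+\eps^2|v_i|^2)\le C_0\kappa$ for all $t\in I$ and $x\in\R^d$;
\item\label{L2} $\sum_{i:\,|z_i-z|\le1}1\le C_0\kappa\eps^d$ for all $t\in I$ and $z\in\R^{2d}$;
\item\label{L3} $\int_I\sum_i(|F_i|-C_0/\eps)_+\,\d t\le\eps^p$.
\end{enumerate}
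\end{assumption}

Constants in this section depend only on $d,\alpha,\zeta,p,C_0$, and $\eps$ is taken small in terms of them. The condition $d\ge3$ ensures that $\eta$ is small. By \ref{L1}, the choice $\sigma=1$ is allowed. For $\sfc=(X,V)\in\Z^{2d}$ we put $\Omega_\sfc(z):=\la z-\sfc\ra^{-p}$.

\begin{theorem}\label{thm:local}
Under Assumption \ref{ass:L}, if $\eps$ is small and $|V|\le C_0/\eps$, then
\[
\int_I\sum_{ij}\Omega_\sfc(z_i)\,e_{ij}\,\d t\le C\kappa\sup_{t\in I}\sum_i\Omega_\sfc(z_i)+C\eps^{p-d-1}.
\]
\end{theorem}

The proof is given in Section \ref{sec:localproof}. It rests on two estimates going in opposite directions: $\cQ$ controls the errors of the normal form with a small constant, and these errors control $\cQ$.

\subsection{Cells and boxes}
For $\sfc=(X,V)\in\Z^{2d}$, let $D_\sfc:=\sfc+[0,1)^{2d}$, and let $S_\sfc$ be the set of points at distance at most $2$ from $D_\sfc$. The \emph{box} $\mathcal B_X\supset S_\sfc$ consists of all $(x,v)$ such that $x$ is at distance at most $2$ from $X+[0,1)^d$. We call $\sfc$ \emph{slow} if $|V|\le6C_0/\eps$, and we write $\cQ_\sfc:=\cQ_V[S_\sfc]$.

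The quantity
\[
\sfd_{ij}:=|v_{ij}|+\big(r_{ij}+|\Theta_i-\Theta_j|\big)^{1/2}
\]
satisfies the triangle inequality. For a bounded weight $w\ge0$ we define
\begin{align*}
\cM[w]&:=\sum_iw_i(t_0)+\frac1\eps\int_I\sum_iw_i\,\d t,\\
\cY[w]&:=\int_I\Big(\sum_{ij}w_i\,r_{ij}^{-\alpha}G_1(x_{ij})\big(|v_{ij}^\perp|+\sfd_{ij}^2\big)+\sum_{ijk}(w_i+w_k)\tau_{ijk}\Big)\d t.
\end{align*}
Both are finite and linear in $w$. Since $\Gamma$ grows linearly,
\begin{equation}\label{eq:eY}
\int_I\sum_{ij}w_i\,(1+|v_{ij}|)\,e_{ij}\,\d t\le C\cY[w].
\end{equation}

\begin{lemma}\label{lem:box}
For every slow $\sfc=(X,V)$,
\[
\cQ_V[\mathcal B_X]\le C\eta,\qquad\cY[\mathcal B_X]\le C,\qquad\cY[D_\sfc]\le C\eta^{1/2}\big(\cQ_\sfc+\cM[D_\sfc]\big).
\]
\end{lemma}

\begin{proof}
Let $\psi\in\KK_V$, and let $\chi(x)\ge0$ be a smooth cutoff equal to one on $\mathcal B_X$. We have
\begin{multline*}
\frac{\d}{\d t}\sum_i\chi_i\,\xi_i\cdot\nabla\psi_i=\sum_i\chi_iq_i+\frac12\sum_{ij}\chi_iK^<_{ij}\cdot(\nabla_x\psi_i-\nabla_x\psi_j)\\
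+\frac12\sum_{ij}(\chi_i-\chi_j)K^<_{ij}\cdot\nabla_x\psi_j+\sum_i(v_i\cdot\nabla\chi_i)\,\xi_i\cdot\nabla\psi_i+\sum_i\chi_iF_i\cdot\nabla_x\psi_i.
\end{multline*}
The difference between $K^<_\lambda$ and $K\one_{|x|\le1}$ is bounded. By \ref{L1}, the two double sums therefore add up to $\frac12\sum_{ij}\chi_is_{ij}+O(\kappa^2)$. Since $|\xi_i\cdot\nabla\psi_i|\le1+|v_i-V|$, the boundary terms are $O(\kappa/\eps)$, and the term containing $\nabla\chi$ is $O(\kappa/\eps^2)$. Integrating over $I$ and using \ref{L3}, we get the first bound.

For the third bound, the term $|\Theta_i-\Theta_j|$ with $r_{ij}\le1$ is dominated by the triple sum, because of \eqref{eq:Theta}. Consider first the pairs and triples with $r_{ij},r_{ik}\le1/2$. By \eqref{eq:D1} for the sets $S_\sfc$ and $\mathcal B_X$, taken in both orders, the terms $|v_{ij}|^2$ and $\tau_{ijk}$ contribute at most $C\eta\cQ_\sfc$. If $|v_{ij}|\ge1$, then $|v_{ij}^\perp|\le|v_{ij}|^2$. Otherwise both particles lie in $S_\sfc$, and \eqref{eq:D2} bounds the contribution of $|v_{ij}^\perp|$ by $C\cQ_\sfc^{3/2}\le C\eta^{1/2}\cQ_\sfc$. All the remaining terms are at most
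\[
C\int_I\sum_{z_i\in D_\sfc}\sum_jG_1(x_{ij})\big(1+r_{ij}+|v_{ij}|^2\big)\d t\le\frac{C\kappa}{\eps^2}\int_I\sum_{z_i\in D_\sfc}1\,\d t\le C\eta\,\cM[D_\sfc].
\]
The same argument, with $V=0$ and a bounded union of boxes in place of $S_\sfc$, gives $\cY[\mathcal B_X]\le C\eta^{3/2}$.
\end{proof}

\subsection{The convexity estimate in one cell}

\begin{proposition}\label{prop:cell}
For every slow $\sfc$ we have $\cQ_\sfc\le C\big(\cM[\Omega_\sfc]+\cY[\Omega_\sfc]+\eps^p\big)$.
\end{proposition}

We would like to repeat the first computation of Lemma \ref{lem:box} with a weight depending on $v$. By \eqref{eq:NF}, such a weight is exchanged between the particles at the rates $J_{ij}$. To estimate this exchange we need to control $D^2\psi$ along the segments joining the particles. This is done in Step 3 below, with weights that depend on positions only.

\begin{proof}
Fix $\sfc=(X,V)$ and $\psi\in\KK_V$. We write
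\[
\Omega:=\Omega_\sfc,\qquad\omega:=\la z-\sfc\ra^{-p-d-2},\qquad\nu_i:=1+|v_i-V|,\qquad\cE:=\cM[\Omega]+\cY[\Omega]+\eps^p.
\]
A function of time is called \emph{harmless} if its norm in $L^1(I)$ is at most $C\cE$. We shall use that $\widetilde\omega_i$ is comparable to $\omega_i$, that $\omega_i\nu_i^2\le C\Omega_i$, and that $|\xi_i\cdot\nabla\psi_i|\le\nu_i$. Moreover, by \ref{L1},
\begin{equation}\label{eq:nu}
\sum_iG_1(x-x_i)\,\nu_i\le C\eta\le C\qquad\text{for all }x.
\end{equation}

\textbf{Step 1: the weights.} Let $\varphi$ be $\omega$ or a component of $\nabla_v\omega$. By Lemma \ref{lem:NF}(b), \eqref{eq:eY}, \ref{L3} and the bound $|v_i|\le C\nu_i/\eps$,
\begin{equation}\label{eq:rho}
\frac{\d}{\d t}\widetilde\varphi_i=\sum_jJ_{ij}+\varrho_i,\qquad|J_{ij}|\le C(\omega_i+\omega_j)r_{ij}^{-\alpha}\one_{r_{ij}\le1},\qquad\sum_i\nu_i|\varrho_i|\text{ is harmless}.
\end{equation}
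We also apply the lemma to $\Omega$ and sum over $i$. Since $|v||\nabla\Omega|\le C\Omega/\eps$, this gives
\begin{equation}\label{eq:sup}
\sup_{t\in I}\sum_i\Omega_i\le C\cE.
\end{equation}
From now on $b_i:=\widetilde{(\nabla_v\omega)}_i$. We have
\begin{equation}\label{eq:taylor}
|\widetilde\varphi_i-\widetilde\varphi_j|\le C(\omega_i+\omega_j)\min\{1,\sfd_{ij}\},\qquad|\widetilde\omega_i-\widetilde\omega_j-b_i\cdot v_{ij}|\le C(\omega_i+\omega_j)\sfd_{ij}^2.
\end{equation}
These bounds follow from Taylor's formula if $\sfd_{ij}\le1$, and they are obvious otherwise.

\textbf{Step 2: spatial averages.} Let $\ell$ range over $\{1,\frac12,\frac14,\dots\}$. For each $\ell$ we put $G_{ik}:=G_\ell(x_{ik})$, $m_i:=\sum_kG_{ik}$, $\pi_{ik}:=G_{ik}/m_i$, and
\[
\bar\varphi_\ell(x):=\frac{\sum_kG_\ell(x-x_k)\widetilde\varphi_k}{\sum_kG_\ell(x-x_k)},\qquad\text{so that}\qquad\bar\varphi_\ell(x_i)=\sum_k\pi_{ik}\widetilde\varphi_k.
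\]
The sum of $1/m_i$ over the particles in a cube of side $\ell$ is bounded, so $\sum_iG_{ik}/m_i\le C$. Since $G_{ij}G_{ik}\le CG_{jk}(G_{ij}+G_{ik})$, we deduce
\begin{equation}\label{eq:two}
\sum_iG_{ij}\pi_{ik}\le CG_{jk}.
\end{equation}
Summing geometric series, we also find, for $r_{ij}>0$,
\begin{equation}\label{eq:dyadic}
\sum_\ell\ell^{-\alpha}G_{ij}\le Cr_{ij}^{-\alpha}G_1(x_{ij}),\qquad\one_{r_{ij}\le1}\,r_{ij}^{-\alpha}\sum_\ell\ell^{1-\alpha}\min\Big\{1,\frac{r_{ij}}\ell\Big\}G_{ik}\le C\tau_{ijk}.
\end{equation}
For a quadruple $(i,j,k,l)$, let $\Omega_*$ be the largest value of $\Omega$ at its members and let $\sfd_*$ be its $\sfd$-diameter. Then
\begin{equation}\label{eq:star}
\sum_\ell\ell^{-\alpha}\sum_{ijkl}G_{ij}\,\pi_{ik}\,\pi_{il}\ \Omega_*\sfd_*^2\quad\text{is harmless}.
\end{equation}
Indeed, $\Omega_*\sfd_*^2$ is at most four times the sum of $\Omega_a\sfd_{ab}^2$ over the members $a,b$ of the quadruple. For each such term we sum out the other two indices, using \eqref{eq:two} when $i$ is one of them, and we apply \eqref{eq:dyadic}.

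We claim that
\begin{equation}\label{eq:bardot}
\sum_\ell\ell^{1-\alpha}\sum_{ij}G_{ij}(\nu_i+\nu_j)\Big|\frac{\d}{\d t}\bar\varphi_\ell(x_i)\Big|\quad\text{is harmless}.
\end{equation}
By \eqref{eq:rho},
\[
\frac{\d}{\d t}\bar\varphi_\ell(x_i)=\sum_{kl}\pi_{ik}\pi_{il}\frac{\dot G_{ik}}{G_{ik}}(\widetilde\varphi_k-\widetilde\varphi_l)+\sum_k\pi_{ik}\varrho_k+\frac12\sum_{kl}(\pi_{ik}-\pi_{il})J_{kl}.
\]
We have $|\dot G_{ik}|\le CG_{ik}|v_{ik}|/\ell$, and by \eqref{eq:taylor}
\[
(\nu_i+\nu_j)|v_{ik}||\widetilde\varphi_k-\widetilde\varphi_l|\le C\Omega_*(1+\sfd_*)\,\sfd_*\min\{1,\sfd_*\}\le C\Omega_*\sfd_*^2.
\]
So the first term is covered by \eqref{eq:star}. For the other two we use
\[
\sum_{ij}G_{ij}(\nu_i+\nu_j)\pi_{ik}\le C\sum_iG_{ik}\nu_i,
\]
which follows from \eqref{eq:two}. By \eqref{eq:nu}, the second term contributes at most $C\sum_k|\varrho_k|$. In the third, $|\pi_{ik}-\pi_{il}|\le C\min\{1,r_{kl}/\ell\}(\pi_{ik}+\pi_{il})$. By \eqref{eq:dyadic} it contributes at most
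\[
C\sum_{kli}\omega_k\nu_i\tau_{kli}\le C\sum_{kli}\Omega_k(1+|v_{ik}|^2)\tau_{kli}.
\]
This is harmless, because $\sum_l\tau_{kli}\le Cr_{ki}^{-\alpha}G_1(x_{ki})$ when $r_{ki}>0$. The claim is proved.

\textbf{Step 3: the Hessian along segments.} For a pair $(i,j)$ and $\theta\in[0,1]$ let
\[
x_\theta:=\theta x_i+(1-\theta)x_j,\qquad\xi_\theta:=(1,\dot x_\theta),\qquad\bar q_{ij}:=\int_0^1D^2\psi(t,x_\theta)[\xi_\theta,\xi_\theta]\,\d\theta.
\]
Define $a^\ell_{ij}:=\ell^{1-\alpha}G_{ij}\,\bar\omega_\ell(x_i)$ and $a_{ij}:=\sum_\ell a^\ell_{ij}$. We prove that
\begin{equation}\label{eq:rods}
\int_I\sum_{ij}a_{ij}\,\bar q_{ij}\,\d t\le C\cE.
\end{equation}
By \eqref{eq:two},
\begin{equation}\label{eq:marg}
\sum_j(a^\ell_{ij}+a^\ell_{ji})\le C\ell^{1-\alpha}\sum_kG_{ik}\omega_k.
\end{equation}
Set $a_i^*:=\sum_j(a_{ij}+a_{ji})$. Then \eqref{eq:marg}, \eqref{eq:nu} and \eqref{eq:sup} give
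\begin{equation}\label{eq:astar}
a_i^*\le C,\qquad\sum_ia_i^*\nu_i\le C\sum_k\omega_k,\qquad a_i^*\le C\cE\,G_1(x_i-X).
\end{equation}
The last inequality and the first bound of Lemma \ref{lem:box}, summed over all boxes, show that
\begin{equation}\label{eq:ends}
\sum_ia_i^*\Big(q_i+\sum_ks_{ik}\Big)\quad\text{is harmless}.
\end{equation}

We now differentiate $\sum_{ij}a_{ij}\Delta_{ij}$, where
\[
\Delta_{ij}:=\int_0^1\xi_\theta\cdot\nabla\psi(t,x_\theta)\,\d\theta-\xi_i\cdot\nabla\psi_i.
\]
The derivative is
\begin{equation}\label{eq:level2}
\sum_{ij}a_{ij}(\bar q_{ij}-q_i)+\sum_{ij}\dot a_{ij}\Delta_{ij}+\sum_{ij}a_{ij}\Big(\int_0^1\ddot x_\theta\cdot\nabla_x\psi(t,x_\theta)\,\d\theta-\dot v_i\cdot\nabla_x\psi_i\Big).
\end{equation}
Since $|\Delta_{ij}|\le2(\nu_i+\nu_j)$, the boundary terms are $O(\cE)$ by \eqref{eq:astar} and \eqref{eq:sup}. The term containing $q_i$ is harmless by \eqref{eq:ends}.

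In the second sum of \eqref{eq:level2}, the part in which the derivative falls on $\bar\omega_\ell$ is harmless by \eqref{eq:bardot}. For the other part, observe that
\[
\partial_\theta\big(\xi_\theta\cdot\nabla\psi(t,x_\theta)\big)=v_{ij}\cdot\nabla_x\psi+D^2\psi[\xi_\theta,x_{ij}],\qquad\int_0^1D^2\psi[x_{ij},x_{ij}]\,\d\theta\le2r_{ij}.
\]
By convexity and the Cauchy--Schwarz inequality, $|\Delta_{ij}|\le|v_{ij}|+(2r_{ij}\bar q_{ij})^{1/2}$. As $|\dot G_{ij}|\le CG_{ij}|v_{ij}|/(\ell+r_{ij})$, we get
\[
a^\ell_{ij}\frac{|\dot G_{ij}|}{G_{ij}}|\Delta_{ij}|\le\frac12a^\ell_{ij}\bar q_{ij}+\frac C\ell a^\ell_{ij}|v_{ij}|^2.
\]
The first term is absorbed by the first sum of \eqref{eq:level2}. The second is harmless after summation, by \eqref{eq:star}.

In the last sum of \eqref{eq:level2}, the forces $F_i$ contribute at most $C\sum_ia_i^*|F_i|$, which is harmless by \eqref{eq:astar} and \ref{L3}. Fix $\theta$ and write $\Psi_{ij}:=\nabla_x\psi(t,\theta x_i+(1-\theta)x_j)$. For the short-range force acting on $i$ we have
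\[
\sum_{ijk}a_{ij}K^<_{ik}\cdot\Psi_{ij}=\frac12\sum_{ijk}a_{ij}K^<_{ik}\cdot(\Psi_{ij}-\Psi_{kj})+\frac12\sum_{ijk}(a_{ij}-a_{kj})K^<_{ik}\cdot\Psi_{kj}.
\]
In the first sum on the right, the terms with $r_{ik}>1/8$ are harmless and the others are nonnegative by convexity. This is the sign we need for the integral over $\theta$. For the subtracted term, which corresponds to $\theta=1$, this sum is harmless by \eqref{eq:ends}.

For the second sum, note that the logarithm of $G_\ell(x-y)\bar\omega_\ell(x)$ is $C/\ell$-Lipschitz in both variables. Hence
\[
|a^\ell_{ij}-a^\ell_{kj}|\le C\min\{1,r_{ik}/\ell\}(a^\ell_{ij}+a^\ell_{kj}).
\]
By \eqref{eq:marg} and \eqref{eq:dyadic}, the second sum is bounded in absolute value by $C\sum_{ikl}\omega_l\tau_{ikl}$, which is harmless. The force acting on $j$ is treated in the same way. This proves \eqref{eq:rods}.

\textbf{Step 4: conclusion.} Let $P_{ij}:=\int_0^1\nabla_x\psi(t,x_\theta)\,\d\theta$, so that $\psi_i-\psi_j=x_{ij}\cdot P_{ij}$, and let $h_{ij}:=|x_{ij}\cdot\dot P_{ij}|$. Differentiating the last identity in time gives the first of the following bounds, and the Cauchy--Schwarz inequality for $D^2\psi$ gives the second:
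\begin{equation}\label{eq:h}
h_{ij}\le C(\nu_i+\nu_j),\qquad r_{ij}^{-\alpha}h_{ij}\le\gamma s_{ij}+\gamma^{-1}r_{ij}^{1-\alpha}\bar q_{ij}\qquad(\gamma>0,\ r_{ij}\le1).
\end{equation}
We use \eqref{eq:rho} and symmetrize in $i,j$. Up to harmless terms,
\begin{multline*}
\frac{\d}{\d t}\sum_i\widetilde\omega_i\,\xi_i\cdot\nabla\psi_i=\sum_i\widetilde\omega_iq_i+\sum_{ij}\widetilde\omega_iK^<_{ij}\cdot(\nabla_x\psi_i-P_{ij})\\
+\frac12\sum_{ij}(\widetilde\omega_i-\widetilde\omega_j)K^<_{ij}\cdot P_{ij}+\frac12\sum_{ij}(K^<_{ij}\cdot b_i)\big(v_{ij}\cdot P_{ij}+x_{ij}\cdot\dot P_{ij}\big).
\end{multline*}
For $r_{ij}\le1/8$, the numbers $K^<_{ij}\cdot(\nabla_x\psi_i-P_{ij})$ and $K^<_{ji}\cdot(\nabla_x\psi_j-P_{ij})$ are nonnegative, and their sum is $s_{ij}$. Also $\omega_i\le C\min\{\widetilde\omega_i,\widetilde\omega_j\}$ unless $\sfd_{ij}>1$. Thus the first double sum is at least $C^{-1}\sum_{ij}\omega_is_{ij}$, up to harmless terms.

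By \eqref{eq:taylor} and \eqref{eq:Sigmadot}, the second line equals, up to harmless terms,
\begin{equation}\label{eq:last}
\sum_{ij}b_i\cdot\Big(\frac{\d}{\d t}\Sigma(x_{ij})\Big)P_{ij}+O\Big(\sum_{ij}\omega_i\,\one_{r_{ij}\le1/4}\,r_{ij}^{-\alpha}h_{ij}\Big).
\end{equation}
We show that the time integral of \eqref{eq:last} is $O(\cE+\mathcal H)$, where
\[
\mathcal H:=\int_I\sum_{\ell\le1/4}\ \sum_{ij:\ \ell/2\le r_{ij}\le2\ell}\bar\omega_\ell(x_i)\,r_{ij}^{-\alpha}h_{ij}\,\d t.
\]
Since $\omega_i$ and $\omega_k$ are comparable when $\sfd_{ik}\le1$,
\begin{equation}\label{eq:compare}
\omega_i\le C\bar\omega_\ell(x_i)+\omega_i\sum_k\pi_{ik}\one_{\sfd_{ik}>1},\qquad\bar\omega_\ell(x_i)\le C\omega_i+C\sum_k\pi_{ik}\,\omega_k\one_{\sfd_{ik}>1}.
\end{equation}
The second term of \eqref{eq:last} is handled by the first inequalities of \eqref{eq:compare} and \eqref{eq:h}, together with \eqref{eq:star}.

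For the first term, a dyadic partition of unity gives $\Sigma=\sum_{\ell\le1/4}\Sigma_\ell$, where $\Sigma_\ell(x)$ is a scalar multiple of $x\otimes x$, is supported in $\ell/2\le|x|\le2\ell$, and satisfies $|\Sigma_\ell|+\ell|\nabla\Sigma_\ell|\le C\ell^{1-\alpha}$. In the term containing $\Sigma_\ell$ we replace $b_i$ by its average $\bar b_\ell(x_i)$. The error is harmless by \eqref{eq:taylor} and \eqref{eq:star}. We then integrate by parts in time. The boundary terms are $O(\cE)$ by \eqref{eq:astar} and \eqref{eq:sup}, and the terms containing the derivative of $\bar b_\ell(x_i)$ are harmless by \eqref{eq:bardot}. What remains is $O(\mathcal H)$, because $|\bar b_\ell|\le C\bar\omega_\ell$ and $|\Sigma_\ell(x_{ij})\dot P_{ij}|\le Cr_{ij}^{-\alpha}h_{ij}$.

Finally, the second inequalities of \eqref{eq:h} and \eqref{eq:compare}, together with \eqref{eq:star} and \eqref{eq:rods}, give for $\gamma\le1$
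\[
\int_I\sum_i\omega_i\Big(q_i+\sum_js_{ij}\Big)\d t\le C(\cE+\mathcal H)\le C\gamma\int_I\sum_{ij}\omega_is_{ij}\,\d t+\frac C\gamma\cE.
\]
We fix $\gamma$ small and absorb the first term on the right. Since $\omega\ge C^{-1}$ on $S_\sfc$ and $\psi$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of the localized estimate}\label{sec:localproof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We use two elementary facts. Since $p>2d$,
\begin{equation}\label{eq:conv}
\sum_{\sfc'\in\Z^{2d}}\Omega_\sfc(\sfc')\,\Omega_{\sfc'}\le C\Omega_\sfc.
\end{equation}
Next, if $|v-V|\ge1/(2\eps)$ then $\Omega_\sfc(x,v)\le C\eps^{p-d-1}\la x-X\ra^{-d-1}$. The second bound of Lemma \ref{lem:box} therefore gives
\begin{equation}\label{eq:fast}
\cY\big[\Omega_\sfc\one_{|v-V|\ge1/(2\eps)}\big]\le C\eps^{p-d-1}.
\end{equation}

\textbf{Step 1.} Let $|V|\le3C_0/\eps$. We apply Lemma \ref{lem:box} and Proposition \ref{prop:cell} to the slow cells, and \eqref{eq:fast} to the others. With \eqref{eq:conv}, this yields
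\[
\cY[\Omega_\sfc]\le C\eta^{1/2}\big(\cM[\Omega_\sfc]+\cY[\Omega_\sfc]\big)+C\eps^{p-d-1}.
\]
For small $\eps$ the term $\cY[\Omega_\sfc]$ on the right is absorbed. By Proposition \ref{prop:cell}, \ref{L2} and $p\ge3d$,
\begin{equation}\label{eq:Qc}
\cQ_\sfc\le C\big(\cM[\Omega_\sfc]+\eps^{p-d-1}\big)\le C\kappa\eps^d\qquad\text{if }|V|\le3C_0/\eps.
\end{equation}

\textbf{Step 2.} Let $|V|\le2C_0/\eps$. We first show that
\begin{equation}\label{eq:passage}
\int_I\sum_{z_i\in D_\sfc}\ \sum_{j:\,r_{ij}\le1/2}r_{ij}^{-\alpha}\,\Gamma(v_{ij})\,\d t\le C\kappa\,\cQ_\sfc.
\end{equation}
If $z_j\in D_{\sfc'}$ with $\sfc'=(X',V')$, then $\Gamma(v_{ij})\le C|v_{ij}|^2/(1+|V-V'|)$. By \eqref{eq:D1} and \eqref{eq:frame}, this cell contributes at most $C\cQ_\sfc\cQ_{\sfc'}$. There are $O(\eps^{-d})$ relevant cells with $|V'|\le3C_0/\eps$, and by \eqref{eq:Qc} they contribute at most $C\kappa\cQ_\sfc$ in total. For the remaining particles $\Gamma(v_{ij})\le C\eps|v_{ij}|^2$. By \eqref{eq:D1} with $S'=\mathcal B_X$, they contribute at most $C\eps\eta\cQ_\sfc=C\kappa\cQ_\sfc$.

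We now estimate $\int_I\sum_{z_i\in D_\sfc}\sum_je_{ij}\,\d t$. The pairs with $|v_{ij}|\ge1$ are covered by \eqref{eq:passage}, and so is the term $\Gamma(v_{ij})$. For the other pairs $z_j\in S_\sfc$, and three terms remain.
\begin{itemize}
\item The term $|v_{ij}^\perp|$ contributes at most $C\cQ_\sfc^{3/2}$, by \eqref{eq:D2}.
\item The term $r_{ij}$ contributes at most $C\kappa\cM[D_\sfc]$, by \ref{L1}.
\item For $|\Theta_i-\Theta_j|$ we use \eqref{eq:Theta}. The triples with $z_k\in S_\sfc$ contribute at most $C\cQ_\sfc^2$, by \eqref{eq:D1}. For the others $|v_{ik}|\ge1$, so $\sum_j\tau_{ijk}\le Cr_{ik}^{-\alpha}\Gamma(v_{ik})$ and \eqref{eq:passage} applies.
\end{itemize}
By \eqref{eq:Qc}, $\cQ_\sfc^{1/2}\le C(\kappa\eps^d)^{1/2}\le C\kappa$. Hence
\[
\int_I\sum_{z_i\in D_\sfc}\sum_je_{ij}\,\d t\le C\kappa\big(\cM[\Omega_\sfc]+\eps^{p-d-1}\big).
\]

\textbf{Step 3.} Let $|V|\le C_0/\eps$. We write the last inequality for all $\sfc'$ with $|V'|\le2C_0/\eps$, multiply it by $\Omega_\sfc(\sfc')$, and sum using \eqref{eq:conv}. The other cells are covered by \eqref{eq:eY} and \eqref{eq:fast}. It remains to note that $\cM[\Omega_\sfc]\le2\sup_I\sum_i\Omega_\sfc(z_i)$.
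\end{proof}

\section{The mean-field limit}\label{sec:MF}

We return to $\mm=1/N$ and state the main result of the paper.

\begin{theorem}[Mean-field limit]\label{thm:MF}
Let $d\ge3$ and $0<\alpha<1$, and let $f_0$ be a bounded, compactly supported probability density on $\R^{2d}$. Let $\ubar u^N\in\UU_L$ converge weakly$^*$ to $\ubar u$, and let $f$ be the solution of Remark \ref{rem:bounded}. Consider any solutions of \eqref{eq:P} such that
\[
W_2(\mu_0^N,f_0)\to0,\qquad\int_0^T\sum_i\big|u_i-\ubar u^N(t,z_i)\big|^2\,\d t\to0.
\]
Then $\sup_{t\le T}W_2(\mu^N_t,f_t)\to0$.
\end{theorem}

\subsection{Propagation of the density bound}

\begin{proof}[Proof of Theorem \ref{thm:MF}]
Let $M_0,R_0$ be such that $f_t\le M_0$ and $f_t$ is supported in $\{|z|\le R_0\}$ for all $t\le T$. It suffices to prove the statement on $[0,T_0]$, for some $T_0\in(0,1]$ depending only on $M_0,R_0,L,d,\alpha,\zeta$. Indeed, the hypothesis then holds again at time $T_0$.

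\textbf{Step 1: the bootstrap assumption.} Fix $p$ such that
\[
p_1:=(p-3d-2)(1-\alpha)^2/8>2d,
\]
and put $\phi_w(z):=\la(z-w)/\eps\ra^{-p}$. Let $\chi_1(z)\in[0,1]$ be smooth, equal to $0$ for $|z|\le R_0+1$ and to $1$ for $|z|\ge R_0+2$. Let $\chi_2(v)\ge0$ be smooth, equal to $0$ for $|v|\le R_0+2$ and to $|v|^2$ for $|v|\ge R_0+3$. Set
\[
\Lambda:=4C_1M_0\int\la z\ra^{-p}\,\d z,
\]
where $C_1\ge1$ is the constant of Step 2, which depends only on $d$ and $p$.

We fix a small $\eps$ and then take $N$ large depending on $\eps$. Let $t_*\le T_0$ be the largest time such that
\begin{equation}\label{eq:boot}
\sup_{w\in\R^{2d}}\int\phi_w\,\d\mu^N_t\le\Lambda\eps^{2d},\qquad\int\chi_2\,\d\mu^N_t\le\eps^{2d}\qquad\text{for all }t\le t_*.
\end{equation}
Both left-hand sides are continuous in $t$, and both inequalities are strict at $t=0$.

For $t\le t_*$, \eqref{eq:boot} implies
\[
\int_{|y-x|\le\eps}(1+|v|^2)\,\d\mu^N_t(y,v)\le C\eps^d\qquad\text{for all }x.
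\]
By \eqref{eq:split} and $\alpha+1<d$, the field $\mathsf F:=K^>_{\eps/4}*\rho^N_t+\ubar u^N$ is then bounded and Lipschitz in $z$, with a constant $L_1$ independent of $\eps$ and $N$.

The rescaled curves $z_i/\eps$ solve \eqref{eq:F} with
\[
\mm=\frac{\eps^{-1-\alpha}}N,\qquad\lambda=\frac14,\qquad F_i=\frac1\eps\big(\mathsf F(t,z_i)+u_i-\ubar u^N(t,z_i)\big).
\]
For $N$ large they satisfy Assumption \ref{ass:L} on every subinterval of $[0,t_*]$ of length at most $\eps$, with some $C_0\ge R_0+5$ independent of $\eps$ and $N$.

\textbf{Step 2: following one cell.} Let $t\le t_*$ and $|w|\le R_0+3$. Let $Z$ be the integral curve of $(v,\mathsf F)$ with $Z(t)=w$. For $T_0$ small we have $|Z(s)-w|\le1/2$ on $[0,t]$. Put
\[
y(s):=\int\phi_{Z(s)}\,\d\mu^N_s,\qquad y^*:=\max_{[0,t]}y.
\]
We apply Lemma \ref{lem:NF}(b) to the rescaled system and to $\varphi=\la z-Z(s)/\eps\ra^{-p}$, and we sum over $i$. Since $\mathsf F$ is Lipschitz and $|\nabla\varphi|\le p\la z-Z/\eps\ra^{-p-1}$, the transport and force terms are bounded by a multiple of $(1+L_1)\sum_i\varphi_i$, up to a contribution of $u_i-\ubar u^N$ whose integral vanishes as $N\to\infty$.

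To estimate the remainder, divide $[0,t]$ into at most $2/\eps$ intervals of length at most $\eps$. On each of them $\varphi$ is comparable to a fixed $\Omega_\sfc$, and Theorem \ref{thm:local} applies. In the original variables we obtain
\[
y^*\le C_1y(0)+\big(C_1(1+L_1)T_0+C\eta\big)y^*+C\eps^{p-d-2},
\]
where $C_1$ depends only on $d$ and $p$. We choose $T_0$ with $C_1(1+L_1)T_0\le1/4$. For $\eps$ small,
\begin{equation}\label{eq:cellmass}
\int\phi_w\,\d\mu^N_t\le2C_1\int\phi_{Z(0)}\,\d\mu^N_0+C\eps^{p-d-2}\le2C_1\int\phi_{Z(0)}f_0\,\d z+C\eps^{p-d-2}.
\end{equation}
The right-hand side is at most $\frac34\Lambda\eps^{2d}$. If moreover $|w|\ge R_0+1$, then $|Z(0)|\ge R_0+1/2$, and it is at most $C\eps^{p-d-2}$. Covering by balls of radius $\eps$, we find
\[
\mu^N_t\big(\{R_0+1\le|z|\le R_0+2\}\big)\le C\beta,\qquad\beta:=\eps^{p-3d-2}.
\]

\textbf{Step 3: the tails.} The gradient of $\chi_1$ is supported in this shell. Theorem \ref{thm:cons} with $\lambda=\beta$ gives, for $t\le t_*$ and $N$ large,
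\begin{equation}\label{eq:tail}
\int\chi_1\,\d\mu^N_t\le C\big(\lambda^{-\alpha}\beta+\lambda^{(1-\alpha)/2}\big)\le C\beta_1,\qquad\beta_1:=\beta^{(1-\alpha)/2}.
\end{equation}
Since $|\nabla\chi_2|\le C|v|\chi_1$, we deduce from \eqref{eq:energy} that $\int|\nabla\chi_2|\,\d\mu^N_t\le C\beta_1^{1/2}$. Theorem \ref{thm:cons} with $\lambda=\beta_1^{1/2}$ now gives
\[
\int\chi_2\,\d\mu^N_t\le C\beta_1^{(1-\alpha)/4}=C\eps^{p_1}.
\]
Finally, if $|w|>R_0+3$, then $\int\phi_w\,\d\mu^N_t\le\eps^p+C\beta_1$ by \eqref{eq:tail}. Together with \eqref{eq:cellmass}, these bounds show that for small $\eps$ both inequalities in \eqref{eq:boot} are strict at $t_*$. Hence $t_*=T_0$.

\textbf{Step 4: identification of the limit.} Let $\mu$ be a limit point given by Corollary \ref{cor:closure}. Estimates \eqref{eq:boot} and \eqref{eq:tail} pass to $\mu_t$, for $t\le T_0$ and every small $\eps$. Thus $\mu_t$ has a bounded density supported in $\{|z|\le R_0+2\}$.

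The fields $\ubar u^N$ are uniformly Lipschitz and converge weakly$^*$, so the control measures converge to $\ubar u\,\mu_t\,\d t$. Therefore $\mu$ solves \eqref{eq:vlasov}, and $\mu=f$ by Remark \ref{rem:bounded}. Moreover $\sup_{t\le T_0}\int\chi_2\,\d\mu^N_t\to0$ by \eqref{eq:boot}. Combined with $|x_i(t)|\le|x_i(0)|+\int_0^t|v_i|\,\d s$, this gives the uniform integrability of $|z|^2$. The convergence thus holds in $W_2$, uniformly on $[0,T_0]$.
\end{proof}

\subsection{A counterexample: Failure for $\alpha\ge1$}\label{sec:counter}
When the potential is unbounded, the Wasserstein distance does not see the energy stored in a close pair. This elementary mechanism shows that the range of $\alpha$ in Theorem \ref{thm:MF} cannot be enlarged.

\begin{proposition}
Let $\alpha\ge1$ and let $f_0$ be a compactly supported probability density. There are solutions of \eqref{eq:intro} with $u_i=0$ and times $t_N\to0$ such that $W_2(\mu^N_0,f_0)\to0$ and $\int|v|^2\,\d\mu^N_{t_N}\to\infty$.
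\end{proposition}

\begin{proof}
Approximate $f_0$ by uniformly bounded configurations with distinct positions. Replace the second particle by a copy of the first, translated in space by a small distance $r$. Fix $N$ and let $y=|x_{12}|$.

As long as $t$ and $y$ stay below some $\delta_N\le1/N$ independent of $r$, all forces other than the one within this pair are bounded independently of $r$. If $\varrho\le\delta_N$ is small enough, we thus have $\ddot y\ge N^{-1}y^{-\alpha}$ while $y\le\varrho$, and $y$ reaches $\varrho$ at a time $t_N\le(2N\varrho^{1+\alpha})^{1/2}\le\delta_N$. At that time
\[
\dot y^2\ge\frac2N\int_r^\varrho s^{-\alpha}\,\d s,
\]
which exceeds $N^2$ if $r$ is small enough.
\end{proof}

\section{Finite particle systems and Gamma-convergence}\label{sec:gamma}

Let $V^L_{\pL^N}$ be the infimum of $J_{\pL^N}$ over the solutions with $u_i=\ubar u(t,z_i)$ for some $\ubar u\in\UU_L$. Let $V^L_\E$ be the infimum of $J_\E(f,\ubar u)$ over $\ubar u\in\UU_L$, with $f$ as in Remark \ref{rem:bounded}.

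\begin{theorem}[Gamma-convergence]\label{thm:gamma}
Let $d\ge3$ and $0<\alpha<1$. Let $f_0$ be a bounded, compactly supported probability density, and let $\mu^N_0$ be any empirical measures with $W_2(\mu_0^N,f_0)\to0$. All particle solutions below start from $\mu^N_0$.
\begin{itemize}
\item[(i)] Every sequence of solutions with bounded cost has a subsequence along which $\mu^N\to\mu$ in $C([0,T];\PP_1)$, with $(\mu,\ubar u)\in\cA_\E(f_0)$ and $J_\E(\mu,\ubar u)\le\liminf J_{\pL^N}$ for some $\ubar u$.
\item[(ii)] For every regular $(\mu,\ubar u)\in\cA_\E(f_0)$ there are solutions, driven by Lipschitz feedbacks, such that $\mu^N\to\mu$ in $C([0,T];\PP_1)$ and $\limsup J_{\pL^N}\le J_\E(\mu,\ubar u)$.
\item[(iii)] We have
\[
V_\E(f_0)\le\liminf_{N\to\infty}V_{\pL^N}(\mu_0^N)\le\limsup_{N\to\infty}V_{\pL^N}(\mu_0^N)\le V_\E^{\rm reg}(f_0).
\]
\item[(iv)] For every $L>0$ we have $V^L_{\pL^N}(\mu_0^N)\to V^L_\E(f_0)$.
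\end{itemize}
\end{theorem}

Item (iv) is the analogue of the limit theorem of \cite{FS} for singular forces. For item (ii) we need a density result, based on the usual regularization of the continuity equation \cite[Section 8.1]{AGS}.

\begin{proposition}[Approximation by Lipschitz feedbacks]\label{prop:dense}
Let $f_0$ be as above and let $(\mu,\ubar u)\in\cA_\E(f_0)$ be regular. There are feedbacks $\ubar u^n\in\UU_{L_n}$ whose solutions $f^n$, starting from $f_0$, converge to $\mu$ in $C([0,T];\PP_1)$ and satisfy $\limsup J_\E(f^n,\ubar u^n)\le J_\E(\mu,\ubar u)$.
\end{proposition}

\begin{proof}
All $L^2$ norms below include integration in time. We write $k_\delta:=k\one_{|x|\le\delta}$.

\textbf{Step 1.} By the superposition principle \cite[Theorem 8.2.1]{AGS}, $\mu_t$ is the law at time $t$ of a random integral curve of the field $(v,K*\rho+\ubar u)\in L^2(\mu)$. With probability $\gamma\le1/2$, replace this curve by a free motion whose initial point is uniformly distributed in a fixed open ball containing the support of $f_0$. Let $Z=(X,V)$ be the resulting process, $\mu^\gamma_t$ its law, and $\rho^\gamma_t$ the law of $X_t$. Put $U^\gamma:=\dot V-K*\rho^\gamma(X)$.

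The free part has a bounded spatial density, and $k\in L^2_{\rm loc}$. Hence \eqref{eq:reg} gives
\[
\lim_{\gamma\to0}\|U^\gamma\|_{L^2}=\|\ubar u\|_{L^2(\mu)},\qquad\varpi(\delta):=\sup_\gamma\|k_{2\delta}*\rho^\gamma\|_{L^2(\rho^\gamma)}\to0\quad\text{as }\delta\to0.
\]

\textbf{Step 2.} Fix $\gamma$ and let $h\to0$. Truncate $\dot V$ at a level so high that the process changes by at most $h^3$ in mean square norm, uniformly in time, and call $A^h$ the truncated acceleration. Then add $h(\mathsf x+t\mathsf v,\mathsf v)$, where $(\mathsf x,\mathsf v)$ is independent and has density proportional to $e^{-\la z\ra}$. Let $Z^h=(X^h,V^h)$ be the new process and $g^h_t$ its density.

The logarithm of the density of the added noise is Lipschitz. Therefore
\[
a^h(t,z):=\mathbb E\big[A^h_t\,\big|\,Z^h_t=z\big]
\]
is bounded and Lipschitz in $z$, and $g^h$ is transported by the flow of $(v,a^h)$.

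The convolutions of $K$ and $k$ with the law of the spatial noise are $Ch^{-2}$-Lipschitz and bounded by $C(h+|x|)^{-\alpha}$. Furthermore, $(h+|x+hy|)^{-\alpha}\le(1+|y|)^\alpha k(x)$. The Lipschitz bound makes the truncation negligible, and dominated convergence gives
\[
K*\rho[g^h](X^h)\to K*\rho^\gamma(X),\qquad k*\rho[g^h](X^h)\to k*\rho^\gamma(X)\qquad\text{in }L^2.
\]
Using also Jensen's inequality, we see that $|a^h|^2$ and $(k*\rho[g^h])^2$ are uniformly integrable with respect to $g^h$, and that
\begin{equation}\label{eq:dense}
\limsup_{h\to0}\big\|a^h-K*\rho[g^h]\big\|_{L^2(g^h)}\le\|U^\gamma\|_{L^2},\qquad\limsup_{h\to0}\big\|k_\delta*\rho[g^h]\big\|_{L^2(g^h)}\le\varpi(\delta).
\end{equation}

\textbf{Step 3.} Let $f^h$ be the transport of $f_0$ by the same flow. It is bounded and compactly supported. Thus $\ubar u^h:=a^h-K*\rho[f^h]$ belongs to some $\UU_L$, and $f^h$ is the corresponding solution.

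The ratio $f^h/g^h$ is constant along the flow. Looking at time zero, we find $f^h\le C_\gamma g^h$ and, uniformly in $t$,
\[
\|f^h_t-g^h_t\|_{L^1}\le2\gamma+o(1),\qquad\|b^h_t\|_{L^1}=o(1),\qquad\text{where }b^h:=\Big(f^h-\frac{g^h}{1-\gamma}\Big)_+.
\]
We use $k\le k_\delta+\delta^{-\alpha}$ twice. Since $b^h\le C_\gamma g^h$, \eqref{eq:dense} first gives $\|k*\rho[b^h]\|_{L^2(g^h)}\to0$. Since $|f^h-g^h|\le g^h+b^h$, it then gives, for every $\delta$,
\[
\limsup_{h\to0}\|\ubar u^h\|_{L^2(g^h)}\le\|U^\gamma\|_{L^2}+\varpi(\delta)+2\gamma\delta^{-\alpha}.
\]
We have $|\ubar u^h|\le|a^h|+C_\gamma\,k*\rho[g^h]$, so $\|\ubar u^h\|_{L^2(b^h)}\to0$ by uniform integrability. The last estimate therefore holds also in $L^2(f^h)$, with an extra factor $(1-\gamma)^{-1/2}$.

We let $h\to0$, $\gamma\to0$ and $\delta\to0$ in this order, and extract a diagonal sequence. Its second moments are bounded, by the computation leading to \eqref{eq:energy}. The $L^1$ estimate above then gives convergence to $\mu$ in $C([0,T];\PP_1)$.
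\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
Item (i) follows from Corollary \ref{cor:closure} and the continuity of $\cS$.

If the particles are driven by a fixed feedback $\ubar u\in\UU_L$, Theorem \ref{thm:MF} gives $\mu^N\to f$ and $J_{\pL^N}\to J_\E(f,\ubar u)$. This proves the upper bound in (iv). Combined with Proposition \ref{prop:dense} and a diagonal argument, it proves (ii). Item (iii) follows from (i) and (ii).

For the lower bound in (iv), take almost optimal feedbacks $\ubar u^N\in\UU_L$ and a weakly$^*$ convergent subsequence, with limit $\ubar u$. Theorem \ref{thm:MF} gives $\mu^N\to f$. By the uniform Lipschitz bound,
\[
\int_0^T\!\!\int|\ubar u^N|^2\,\d\mu^N_t\,\d t=\int_0^T\!\!\int|\ubar u^N|^2f\,\d z\,\d t+o(1),
\]
and we conclude by weak lower semicontinuity in $L^2(f)$.
\end{proof}

\begin{corollary}[Problems with congestion]\label{cor:cong}
In the setting of Theorem \ref{thm:gamma}, fix $\gamma>0$ and standard mollifiers $\chi_\ell$ on $\R^d$. Let $V_{N,\ell}$ be the infimum of $J_{\pL^N}+\gamma\int_0^T\|\rho^N_t*\chi_\ell\|_{L^2}^2\,\d t$. Then
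\[
V_*:=\min_{\cA_\E(f_0)}\Big(J_\E+\gamma\int_0^T\|\rho_t\|_{L^2}^2\,\d t\Big)
\]
is attained, and $\lim_{\ell\to0}\limsup_{N\to\infty}|V_{N,\ell}-V_*|=0$.
\end{corollary}

\begin{proof}
Define $V_*$ at first as an infimum. Pairs with finite penalized cost are regular, and $\|\rho*\chi_\ell\|_{L^2}\le\|\rho\|_{L^2}$. By Theorem \ref{thm:gamma}(ii), $\limsup_NV_{N,\ell}\le V_*$ for every $\ell$.

Conversely, take almost minimizers along any sequence with $\ell\to0$, $N\to\infty$ and bounded values $V_{N,\ell}$. Theorem \ref{thm:gamma}(i) and the weak lower semicontinuity of the $L^2$ norm produce an admissible pair whose penalized cost is at most $\liminf V_{N,\ell}$. Both assertions follow.
\end{proof}

\appendix
\section{Existence of particle trajectories}\label{app}

\begin{lemma}
For every $\ubar u\in\UU_L$ and every initial configuration, \eqref{eq:P} with $\mm=1/N$ and $u_i=\ubar u(t,z_i)$ has a solution on $[0,T]$.
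\end{lemma}

\begin{proof}
Starting from a time $t_0$, we let particles with the same position and velocity move together. For any other pair, $r_{ij}\ge c(t-t_0)$ for a short time, along all paths whose velocities stay close to the initial ones. Since $(t-t_0)^{-\alpha}$ is integrable, Schauder's theorem gives a local solution.

Consider a maximal solution, defined at least on $[0,t_*)$. Its velocities are bounded by \eqref{eq:energy}. With $a(x)=(\delta^2+|x|^2)^{1/2}$ we have
\[
\frac{\d}{\d t}\sum_{ik}\nabla a(x_{ik})\cdot v_{ik}\ge\sum_{ijk}K(x_{ij})\cdot\big(\nabla a(x_{ik})-\nabla a(x_{jk})\big)-2L.
\]
Every term of the triple sum is nonnegative. We keep those with $k=j$, integrate in time and let $\delta\to0$. This shows that $r_{ij}^{-\alpha}\in L^1(0,t_*)$. The velocities therefore have limits at $t_*$, and the solution extends to $t_*$, and beyond it if $t_*<T$.
\end{proof}

\end{document}
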